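\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newtheorem{bigthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\begin{document}
\title[Averages of Riemann sums]{The Marcinkiewicz--Salem conjecture and
rates of divergence of averages of Riemann sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_nf(x)=\frac1n\sum_{j<n}f(x+j/n)$ be the Riemann sums of a function on
the circle. Marcinkiewicz and Salem conjectured in 1940 that
$\frac1N\sum_{n\le N}R_nf$ converges almost everywhere to $\int f$ for every
$f\in L^2$. We prove this conjecture and find the critical exponent: the
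maximal operator is bounded on $L^p$ if and only if $p>p_0$, where
$p_0=1.4214\ldots$ solves $p^p(p-1)^{2-p}=1$.

For $p<p_0$ the averages can diverge almost everywhere, and we determine the
power of $\log N$ in their maximal rate of divergence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We begin with two theorems on pointwise behavior. Both follow from the
maximal estimates stated in Section~\ref{sect:results}.

For $f$ on $\T=\R/\Z$, the Riemann sums and their averages are
\[
R_nf(x)=\frac1n\sum_{j=0}^{n-1}f\Bigl(x+\frac jn\Bigr),\qquad
A_Nf=\frac1N\sum_{n\le N}R_nf .
\]
For $1\le p\le2$, let $p'$ be the conjugate exponent and put
\[
\gamma(p)=p^{-2/p}(p')^{-2/p'},\qquad \beta(p)=\gamma(p)-1/p',
\]
with $\gamma(1)=1$. The function $\beta$ is continuous and decreases strictly
from $\beta(1)=1$ to $\beta(2)=-1/4$. Its zero $p_0=1.4214\ldots$ is the
solution in $(1,2)$ of $p^p(p-1)^{2-p}=1$.

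\begin{bigthm}\label{big:conv}
Let $p>p_0$ and $f\in L^p(\T)$. Then
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\Bigl|R_nf(x)-\int f\Bigr|=0\quad\text{a.e.}
\]
In particular, $A_Nf\to\int f$ almost everywhere for every $f\in L^2(\T)$.
\end{bigthm}

\begin{bigthm}\label{big:rate}
Let $1\le p<p_0$, so that $\beta(p)>0$.
\begin{enumerate}
\item If $\alpha>\beta(p)$, then for every $f\in L^p(\T)$,
\[
\lim_{N\to\infty}\frac1{N(\log N)^\alpha}\sum_{n\le N}R_nf(x)=0\quad\text{a.e.}
\]
\item If $\alpha<\beta(p)$, then there is a non-negative $f\in L^p(\T)$ with
\[
\limsup_{N\to\infty}\frac1{N(\log N)^\alpha}\sum_{n\le N}R_nf(x)=\infty\quad\text{a.e.}
\]
\end{enumerate}
\end{bigthm}

\begin{rem*}
Jessen \cite{Jessen} proved that the Riemann sums of an integrable function
converge almost everywhere along any sequence in which each term divides the
next. Along all the integers they can diverge even for bounded $f$, as Rudin
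\cite{Rudin} showed. Marcinkiewicz and Salem \cite{MS} proved that $A_Nf$
converges almost everywhere under a weak smoothness assumption, and conjectured
that $f\in L^2$ is enough. Bourgain \cite{Bourgain90} proved the weaker
statement in which $A_Nf$ is replaced by the logarithmic average
$(\log N)^{-1}\sum_{n\le N}R_nf/n$. See \cite{RW} for a survey. To our
knowledge the conjecture itself has remained open. Theorem~\ref{big:conv}
proves it, and shows that for almost every $x$ the Riemann sums converge to
the integral along a set of integers of natural density one.
\end{rem*}

Our starting point is the work of Quas and Wierdl \cite{QW} on the companion
conjecture of Khintchine \cite{Khintchine}, which concerns the averages of
$M_nf(x)=f(nx)$. The two families of operators are related by
$R_n=M_nM_n^*$. Khintchine's conjecture was disproved by Marstrand
\cite{Marstrand}. Quas and Wierdl explained its failure by transferring $M_n$
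to translation of the real line by $\log n$. The averages over the dyadic
ranges of $n\le N$ then live on about $\log N$ disjoint sets, and this
produces divergence in $L^p$ at every rate below $(\log N)^{1/p}$.

We show that the same mechanism decides the problem for Riemann sums. For a
prime $q$, the operator $R_q$ is a conditional expectation, so it cannot act as
translation by $\log q$. It can, however, contain that translation with a
certain weight, and the largest possible weight in $L^p$ turns out to be
$\gamma(p)$. This weight is paid once for each prime factor of $n$, which costs
$(\log N)^{\gamma(p)-1}$ on average. Together with the gain $(\log N)^{1/p}$
this gives $(\log N)^{\beta(p)}$. Section~\ref{sect:lower} carries out this
construction, and Sections~\ref{sect:model}--\ref{sect:upper} prove that the
exponent cannot be exceeded.

Besides the logarithmic line of \cite{QW}, we use two ideas from the theory of
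multiplicative functions. Section~\ref{sect:model} is an operator version of
the continuous model of Wirsing \cite{Wirsing} and of Granville and
Soundararajan \cite{GS}. The constant $1/\pi$ in Section~\ref{sect:L2} arises
as it does in the Lipschitz estimates for mean values obtained by Hal\'asz's
method; see \cite{GS}.

\section{Background and Statement of Results}\label{sect:results}

The operator $R_n$ is conditional expectation onto the $1/n$-periodic
functions. These operators commute, and $R_{mn}=R_mR_n$ when $m$ and $n$ are
coprime. We write
\[
A^*f=\sup_NA_N|f|,\qquad A_X^*f=\sup_{N\le X}A_N|f|.
\]
Neither supremum changes if $N$ is allowed to be any real number $\ge1$. The
letter $q$ always denotes a prime. Constants $c,C,K>0$ may depend on $p$ and on
the small parameters $\epsilon,\eta$, but on nothing else. By monotone
convergence it is enough to prove upper bounds for bounded $f$.

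\begin{fact}[Stein \cite{Stein}, Sawyer \cite{Sawyer}]\label{fact:div}
Let $1\le p<\infty$, let $c_N\ge0$, and put $\mathcal Mf=\sup_Nc_NA_N|f|$. If
$\mathcal M$ is not of weak type $(p,p)$, then $\mathcal Mf=\infty$ almost
everywhere for some non-negative $f\in L^p$.
\end{fact}

Indeed, choose $f_k\ge0$ such that $\delta_k=|\{\mathcal Mf_k>k\}|$ exceeds
$2^k\|f_k\|_p^p$. Take $\lceil1/\delta_k\rceil$ independent random translates
of each $f_k$, and let $f$ be the supremum of all of them. Then $f\in L^p$, and
the Borel--Cantelli lemma and Fubini's theorem show that almost surely
$\mathcal Mf=\infty$ almost everywhere.

\begin{thm}\label{thm:max}
The operator $A^*$ is bounded on $L^p(\T)$ if and only if $p>p_0$.
\end{thm}

\begin{thm}\label{thm:norm}
Let $1<p\le p_0$ and $\epsilon>0$. For all large $X$,
\[
c(\log X)^{\beta(p)}\le\|A_X^*\|_{L^p\to L^p}\le C(\log X)^{\beta(p)+\epsilon}.
\]
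\end{thm}

\begin{proof}[Proof of Theorem \ref{big:conv}]
If $g$ is continuous, then $R_ng\to\int g$ uniformly. The upper limit of the
averages in the theorem is therefore at most $A^*(f-g)+\|f-g\|_1$. We may
assume $p<\infty$. Let $g\to f$ in $L^p$ and apply Theorem~\ref{thm:max}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big:rate}]
The upper bound in Theorem~\ref{thm:norm} also holds for $p=1$, because
$A_X^*f\le2\sum_{2^i\le2X}A_{2^i}|f|$. If $\alpha>\beta(p)$ and
$\log X_k=2^k$, it gives $\sum_k2^{-k\alpha}\|A^*_{X_k}f\|_p<\infty$. This
proves (1).

For (2) we may assume $\alpha\ge0$. Let
$\mathcal Mf=\sup_{N\ge3}(\log N)^{-\alpha}A_N|f|$, and choose
$p_1\in(p,p_0)$ with $\alpha<\beta(p_1)$. The operator $\mathcal M$ is bounded
on $L^\infty$, and by Theorem~\ref{thm:norm} it is unbounded on $L^{p_1}$. By
the Marcinkiewicz interpolation theorem it is not of weak type $(p,p)$. Now
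apply Fact~\ref{fact:div}, noting that each $A_Nf$ is finite almost everywhere.
\end{proof}

\section{Transference to the Logarithmic Line}\label{sect:model}

We introduce a real variable $t$ that records $\log n$. The prime number
theorem gives $\sum_{q\le y}1/q=\log\log y+B+O((\log y)^{-2})$, where $B>0$ is
Mertens' constant. Put $u_0=e^{-B}$, and divide $(u_0,\infty)$ into consecutive
intervals $J_2,J_3,J_5,\ldots$ with $\int_{J_q}du/u=1/q$. The right endpoint of
$J_q$ is $\exp(\sum_{q'\le q}1/q'-B)$, so
\begin{equation}\label{eq:Jq}
|u-\log q|\le C/\log q\qquad(u\in J_q).
\end{equation}
Let $P_u=R_q$ for $u\in J_q$, and let $P_u$ be the identity $I$ for
$0<u\le u_0$.

We work with functions $F(t,x)$ on $\R\times\T$. The operators $P_u$ act in
$x$, convolutions act in $t$, and $(k\otimes f)(t,x)=k(t)f(x)$. Put
$S_uF(t,x)=F(t-u,x)$ and $U_u=P_uS_u$. For $0<v\le T$ define
\[
Z(v,T)=\exp\Bigl(\int_v^T(U_u-I)\frac{du}u\Bigr)
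=\frac vT\exp\Bigl(\int_v^TU_u\frac{du}u\Bigr),\qquad
W_T=\int_0^TU_u\,du .
\]
All these operators are positive and commute, and $Z(v,T)$ is a contraction on
every $L^p(\R\times\T)$. For $h$ on $\T$, put
$h^T(t,x)=\mathbf 1_{(0,T]}(t)P_th(x)$. Then
\begin{equation}\label{eq:W}
W_T(k\otimes h)=k*h^T,\qquad\|h^T\|_p\le T^{1/p}\|h\|_p .
\end{equation}

We also need the scalar analogue of $Z$. For $1\le\theta\le2$, let
$\zeta_v^\theta$ be the law of the sum of the points of a Poisson process of
intensity $\theta\,du/u$ on $(0,v]$. This is a generalized Dickman
distribution, with Fourier transform
$\exp(\theta\int_0^v(e^{-i\tau u}-1)\,du/u)$. We abbreviate $\zeta_v^1$ to
$\zeta_v$, and put $\phi_v(t)=v^{-1}e^{-|t|/v}$.

\begin{lem}\label{lem:dickman}
The law $\zeta_v^\theta$ has a density, which is at most $C\phi_v$ everywhere
and at least $c/v$ on $[v/2,v]$. Moreover
$v\,\partial_v\zeta^\theta_v=\theta(S_v-I)\zeta_v^\theta$.
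\end{lem}

\begin{proof}
The differential equation is read off from the Fourier transform. For the
bounds we may take $v=1$, by scaling; write $\zeta=\zeta^\theta_1$.
Differentiating the Fourier transform in $\tau$ gives
$t\,\zeta=\theta\,\mathbf 1_{[0,1]}*\zeta$. For $0<t\le1$ we have
$\zeta([0,t])\le t^\theta$, the probability that there is no point in $(t,1]$.
So there is no atom at $0$, and $\zeta$ has the bounded density
$\theta\,\zeta([t-1,t])/t$ on $t>0$. The upper bound follows because $\zeta$
has all exponential moments. The lower bound follows from
$\zeta([0,1/2])\ge c$: with probability $8^{-\theta}$ there is no point in
$(1/8,1]$, and the sum of the other points has mean at most $1/4$.
\end{proof}

From now on, sums and suprema over $T$ are taken over $T\in\{1,2,4,\ldots\}$
unless stated otherwise. Define
\[
G_Tf=W_TZ(u_0,T)(\zeta_{u_0}\otimes f),\qquad
\mathcal G_Tf(x)=\sup_t|G_Tf(t,x)|.
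\]
Functions in the range of $W_T$ are continuous in $t$, so such suprema are
measurable.

\begin{lem}\label{lem:transfer}
For $1\le p<\infty$ and $3\le X\le\infty$,
\[
\|A_X^*\|_{L^p\to L^p}\le C+C\sup_{f\ge0,\ \|f\|_p\le1}
\Bigl\|\sup_{T\le C\log X}\mathcal G_Tf\Bigr\|_p .
\]
\end{lem}

\begin{proof}
Let $f\ge0$. For an integer $t\ge0$, let $D_tf$ be the sum of $R_nf/n$ over
squarefree $n\in(e^{t-1},e^t]$. Every integer is the product of a squarefull
number $m$ and a squarefree number coprime to $m$. Hence
\[
A_X^*f\le C\sum_{m\text{ squarefull}}\frac1m\ \sup_{t\le1+\log X}D_tR_mf .
\]
The sum of $1/m$ converges, so it is enough to bound
$\sup_{2\le t\le1+\log X}D_tf$.

Given $t\ge2$, choose a power of two $T\le Ct$ such that $J_q\subset(0,T]$ for
all $q\le e^t$. Each $n$ occurring in $D_t$ satisfies
$1\le CT^{-1}\phi_1(t-\log n)\sum_{q\mid n}\log q$. Therefore
\[
D_tf\le\frac CT\Bigl(\sum_{q\le e^t}\frac{\log q}qR_qS_{\log q}\Bigr)
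\exp\Bigl(\sum_{q\le e^t}\frac1qR_qS_{\log q}\Bigr)(\phi_1\otimes f)(t,\cdot).
\]
Consider the cone of non-negative $F$ with $S_sF\le e^{|s|}F$ for all real $s$.
It contains $\phi_1\otimes f$ and is preserved by every $R_q$ and $S_u$. On
this cone, \eqref{eq:Jq} gives
\[
\frac1qR_qS_{\log q}\le\Bigl(1+\frac C{\log q}\Bigr)\int_{J_q}U_u\frac{du}u,
\qquad
\frac{\log q}qR_qS_{\log q}\le C\int_{J_q}U_u\,du .
\]
Applying these inequalities term by term, we obtain
\[
D_tf\le C\,W_TZ(u_0,T)\Lambda(\phi_1\otimes f)(t,\cdot),\qquad
\Lambda=\exp\Bigl(\sum_q\frac C{\log q}\int_{J_q}U_u\frac{du}u\Bigr).
\]
Expanding the exponential gives $\Lambda F=\sum_m\lambda_m*R_mF$, where the
$\lambda_m$ are positive measures on $\R$ whose masses add up to
$\exp(\sum_qC/(q\log q))<\infty$. Since $\phi_1\le C\phi_1*\zeta_{u_0}$, we
conclude that $D_tf\le C\sum_m\|\lambda_m\|\,\mathcal G_T(R_mf)$. The lemma
follows.
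\end{proof}

We compare $G_Tf$ with the evolution in which $t$ is forgotten. Put
\[
f_u=\exp\Bigl(\int_0^u(P_w-I)\frac{dw}w\Bigr)f,\qquad b_u=(P_u-I)f_u,\qquad
\mathcal Lf=\sup_T\frac1T\int_0^TP_wf_T\,dw .
\]
Thus $u\,\partial_uf_u=b_u$, and for $u\le u_0$ we have $f_u=f$ and $b_u=0$.

\begin{lem}\label{lem:log}
Let $1<p\le2$ and $0<\eta<1$.
\begin{enumerate}
\item If $f\ge0$, then $\|\mathcal Lf\|_p\le C\|f\|_p$.
\item $\int_0^\infty\|b_u\|_2^2\,du/u\le\frac12\|f\|_2^2$.
\item If $f\ge0$ and $d_u=(|b_u|-\eta f_u)_+$, then
$\int_0^\infty\|d_u\|_p^p\,du/u\le C\|f\|_p^p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a Poisson process of intensity $du/u$ on $(0,\infty)$. Let $\Sigma_T$
be the sum of its points in $(0,T]$, and let $n_T$ be the product of the primes
$q$ for which $J_q\cap(0,T]$ contains a point. Then $f_T=\mathbb E\,R_{n_T}f$,
and Mecke's formula \cite[Theorem 4.1]{LP} gives
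\[
\int_0^TP_wf_T\,dw=\mathbb E\,[\Sigma_TR_{n_T}f].
\]
The law of $\Sigma_T/T$ is $\zeta_1$, which has all moments. By H\"older's
inequality, $(\mathcal Lf)^p\le C\,\mathbb E\sup_T(R_{n_T}f)^p$. For each
realization $n_T$ divides $n_{2T}$, so $(R_{n_T}f)$ is a reverse martingale.
Now apply Doob's inequality.

(2) Integrate the identity $u\,\partial_u\|f_u\|_2^2=-2\|b_u\|_2^2$.

(3) Suppose $y\ge0$, $y+b\ge0$ and $|b|\ge\eta y$. Then
$(y+b)^p-y^p-py^{p-1}b\ge c|b|^p$, by homogeneity, compactness and strict
convexity. Since $f_u+b_u=P_uf_u$ has norm at most $\|f_u\|_p$,
\[
-u\,\partial_u\|f_u\|_p^p=-p\int f_u^{p-1}b_u
\ge\int\bigl((f_u+b_u)^p-f_u^p-pf_u^{p-1}b_u\bigr)\ge c\|d_u\|_p^p .
\]
Integrate in $u$.
\end{proof}

Let $(k_u)$ be a differentiable family of kernels on $\R$, and write
$\dot k_u=u\,\partial_uk_u$. We differentiate $Z(u,T)(k_u\otimes f_u)$ in $u$,
using $U_u(k_u\otimes f_u)=S_uk_u\otimes(f_u+b_u)$, and integrate from $v$ to
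$T$. The result is
\begin{multline}\label{eq:duhamel}
Z(v,T)(k_v\otimes f_v)=k_T\otimes f_T\\
+\int_v^TZ(u,T)\Bigl[\bigl((S_u-I)k_u-\dot k_u\bigr)\otimes f_u
+(S_u-I)k_u\otimes b_u\Bigr]\frac{du}u .
\end{multline}
For $k_u=\zeta_u$, the first term in the bracket vanishes by
Lemma~\ref{lem:dickman}. Put $\psi_u=(S_u-I)\zeta_u$, and for integers $s\ge0$
define
\[
E_{s,T}f=\int_{2^{-s-1}T}^{2^{-s}T}W_TZ(u,T)(\psi_u\otimes b_u)\frac{du}u,
\qquad\mathcal E_sf=\sup_T\sup_t|E_{s,T}f| .
\]
Each $E_{s,T}$ is linear in $f$. Taking $v=u_0$ in \eqref{eq:duhamel} gives
$G_Tf=W_T(\zeta_T\otimes f_T)+\sum_sE_{s,T}f$. Since $\zeta_T\le C/T$, we have
for $f\ge0$
\begin{equation}\label{eq:split}
\sup_T\mathcal G_Tf\le C\mathcal Lf+\sum_{s\ge0}\mathcal E_sf .
\end{equation}

\section{The Marcinkiewicz--Salem Conjecture}\label{sect:L2}

The eigenvalues of $R_q$ are $0$ and $1$, so they cannot follow the oscillation
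of $q^{i\tau}$. The next lemma turns this into smoothness in $t$.

\begin{lem}\label{lem:smooth}
For $0<u\le T$, the operator $(S_u-I)Z(u,T)$ has norm at most
$C(u/T)^{1-1/\pi}$ on $L^2(\R\times\T)$.
\end{lem}

\begin{proof}
The operator is a Fourier multiplier. At the frequency
$(\tau,k)\in\R\times\Z$, its symbol has modulus
\[
|e^{-i\tau u}-1|\exp\Bigl(\int_u^T\bigl(\chi(w)\cos\tau w-1\bigr)\frac{dw}w\Bigr),
\]
where $\chi(w)\in\{0,1\}$ is the eigenvalue of $P_w$ on $e^{2\pi ikx}$. We have
$\chi(w)\cos\tau w\le(\cos\tau w)_+$. The periodic function $(\cos y)_+$ has
mean $1/\pi$, so integration by parts shows that
$\int_{y_1}^{y_2}((\cos y)_+-1/\pi)\,dy/y$ is bounded uniformly for
$1\le y_1\le y_2$.

Let $\tau\ne0$ and $u'=\max(u,1/|\tau|)$. If $u'\le T$, we discard the range
$w<u'$, where the integrand is non-positive, and find that the exponential is
at most $C(u'/T)^{1-1/\pi}$. If $u'>T$ the same bound is trivial. Finally,
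$|e^{-i\tau u}-1|\le2u/u'\le2(u/u')^{1-1/\pi}$.
\end{proof}

\begin{prop}\label{prop:L2}
$\|\mathcal E_sf\|_2\le C2^{-s(1/2-1/\pi)}\|f\|_2$.
\end{prop}

\begin{proof}
By \eqref{eq:W}, $W_TZ(u,T)(\psi_u\otimes h)=\zeta_u*F$ with
$F=(S_u-I)Z(u,T)h^T$. The Cauchy--Schwarz inequality gives
$\sup_t|\zeta_u*F(t,x)|\le Cu^{-1/2}\|F(\cdot,x)\|_2$. Hence, by
Lemma~\ref{lem:smooth},
\[
\Bigl\|\sup_t|W_TZ(u,T)(\psi_u\otimes h)|\Bigr\|_2
\le Cu^{-1/2}(u/T)^{1-1/\pi}T^{1/2}\|h\|_2=C(u/T)^{1/2-1/\pi}\|h\|_2 .
\]
It follows that
\[
\|\mathcal E_sf\|_2^2\le\sum_T\Bigl\|\sup_t|E_{s,T}f|\Bigr\|_2^2
\le C2^{-2s(1/2-1/\pi)}\sum_T\int_{2^{-s-1}T}^{2^{-s}T}\|b_u\|_2^2\frac{du}u .
\]
The ranges of integration do not overlap, so Lemma~\ref{lem:log}(2) completes
the proof.
\end{proof}

Since $1/\pi<1/2$, these bounds are summable in $s$. By \eqref{eq:split} and
Lemmas \ref{lem:transfer} and~\ref{lem:log}(1), $A^*$ is bounded on $L^2$. This
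proves the conjecture of Marcinkiewicz and Salem.

\section{Proofs of the Upper Bounds}\label{sect:upper}

Fix $1<p\le2$, and write $r=p'$, $\gamma=\gamma(p)<1$ and
$\beta_+=\max(\beta(p),0)$. Let $a_v=v^{-1}\mathbf 1_{[-v/2,v/2]}$. To reach the
critical exponent we use positivity in place of the Fourier transform. The
first lemma says that the adjoint evolution contracts, at rate $1-\gamma$, any
function that is much larger than its local averages in $t$.

\begin{lem}\label{lem:step}
Let $0<\epsilon<1-\gamma$. There is a $K$ such that for all $v>0$ and all
non-negative $H\in L^r(\R\times\T)$,
\[
\|Z(v/2,v)^*H\|_r\le2^{\gamma-1+\epsilon}\|H\|_r+K\|a_v*H\|_r .
\]
\end{lem}

\begin{proof}
Choose an integer $L\ge3/\epsilon$. Fix $u>0$ and $t$, and write $P=P_u$ and
$H_l(x)=H(t+lu,x)$ for $0\le l\le L$. Let $\Omega_l$ be the set of $x$ for which
$l$ is the first index maximizing $H_l(x)$. Put
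$H_l'=H_l\mathbf 1_{\Omega_l}$ and $H_l''=H_l-H_l'$. Then
\begin{equation}\label{eq:small}
(H_l'')^r\le\sum_{l'\ne l}H_l^{r-1}H_{l'} .
\end{equation}

We first treat the disjointly supported functions $H_l'$. Let
$\sigma_l=P\mathbf 1_{\Omega_l}$, $\rho_l=P((H_l')^r)$ and $\rho=\sum_l\rho_l$.
Where $\rho>0$, put $z_l=\sigma_l+\rho_l/\rho$, so that $\sum_lz_l=2$. The
weighted arithmetic--geometric mean inequality gives
$y^{1/p}z^{1/r}\le p^{-1/p}r^{-1/r}(y+z)=\sqrt\gamma\,(y+z)$ for $y,z\ge0$.
Combining it with the conditional H\"older inequality, we get
\[
P((H_l')^{r-1})\le\rho_l^{1/p}\sigma_l^{1/r}\le\sqrt\gamma\,\rho^{1/p}z_l,
\qquad
PH_l'\le\rho_l^{1/r}\sigma_l^{1/p}\le\sqrt\gamma\,\rho^{1/r}z_l .
\]
The left sides vanish where $\rho=0$. Also
$\sum_lz_lz_{l+1}\le(\sum_{l\text{ even}}z_l)(\sum_{l\text{ odd}}z_l)\le1$.
Therefore
\begin{equation}\label{eq:gamma}
\sum_{l<L}\int_\T(H_l')^{r-1}PH'_{l+1}
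=\sum_{l<L}\int_\T P((H_l')^{r-1})\,PH'_{l+1}
\le\gamma\int_\T\rho\le\gamma\sum_{l\le L}\|H_l\|_r^r .
\end{equation}
By the inequalities of H\"older and Young,
\begin{align*}
\int_\T H_l^{r-1}PH_{l+1}-\int_\T(H_l')^{r-1}PH_{l+1}'
&\le\|H_l\|_r^{r-1}\|H_{l+1}''\|_r+\|H_l''\|_r^{r-1}\|H_{l+1}\|_r\\
&\le\sum_{i\in\{l,l+1\}}\bigl(L^{-1}\|H_i\|_r^r+C\|H_i''\|_r^r\bigr).
\end{align*}
Sum over $l<L$, use \eqref{eq:small} and \eqref{eq:gamma}, integrate in $t$ and
divide by $L$. This gives
\[
\langle H^{r-1},U_u^*H\rangle\le(\gamma+3/L)\|H\|_r^r
+C\sum_{0<|j|\le L}\langle H^{r-1},S_{ju}H\rangle .
\]

Now average over $u\in[v/2,v]$ with respect to the probability measure
$du/(u\log2)$, and let $\overline U$ be the average of $U_u$. For
$0<|j|\le L$, the average of $S_{ju}H$ is bounded by $C$ times a sum of at most
$L$ translates of $a_v*H$. Hence
\begin{equation}\label{eq:range}
\langle H^{r-1},\overline U^*H\rangle
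\le(\gamma+\epsilon)\|H\|_r^r+K\|H\|_r^{r-1}\|a_v*H\|_r .
\end{equation}
The functions $H(s)=\exp(s(\overline U^*-I))H$, $s\ge0$, are non-negative and
satisfy $\|a_v*H(s)\|_r\le\|a_v*H\|_r$. Applying \eqref{eq:range} to $H(s)$
gives
\[
\frac d{ds}\|H(s)\|_r\le(\gamma-1+\epsilon)\|H(s)\|_r+K\|a_v*H\|_r .
\]
Since $H(\log2)=Z(v/2,v)^*H$, the lemma follows by integration.
\end{proof}

\begin{prop}\label{prop:block}
Let $\epsilon>0$ and $0<v\le T$. For non-negative $F\in L^p(\R\times\T)$,
\[
\Bigl\|\sup_t\,a_v*Z(v,T)F\Bigr\|_{L^p(\T)}
\le C(T/v)^{\beta_++\epsilon}\,T^{-1/p}\|F\|_p .
\]
\end{prop}

\begin{proof}
We may assume $\epsilon<1-\gamma$. Put $v_j=2^{-j}T$. If
$v_{\ell+1}<v\le v_\ell$, then $a_v\le2a_{v_\ell}$, and the contraction
$Z(v,v_\ell)$ can be absorbed in $F$. So we may also assume $v=v_\ell$.

Fix a measurable function $t(x)$ and a function $g\ge0$ on $\T$ with
$\|g\|_r=1$. Put
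\[
\Gamma_j(t,x)=g(x)\,a_{v_j}(t-t(x)),\qquad x_j=\|Z(v_j,T)^*\Gamma_j\|_r .
\]
By linearization of the supremum and duality, it is enough to show that
\begin{equation}\label{eq:goal}
x_\ell\le C_02^{\ell(\beta_++\epsilon)}T^{-1/p}\qquad(\ell\ge0)
\end{equation}
with $C_0$ independent of $t(\cdot)$ and $g$.

For $j\le\ell$ let $y_j=\|Z(v_j,T)^*\Gamma_\ell\|_r$. This sequence is
non-increasing, with $y_0=2^{\ell/p}T^{-1/p}$ and $y_\ell=x_\ell$. The kernel
$a_{v_j}*a_{v_\ell}$ is at most the sum of two translates of $a_{v_j}$, so
$\|a_{v_j}*Z(v_j,T)^*\Gamma_\ell\|_r\le2x_j$. Lemma~\ref{lem:step} now gives
\[
y_{j+1}\le\lambda y_j+2Kx_j,\qquad\lambda=2^{\gamma-1+\epsilon}<1 .
\]
We stop the iteration $m$ steps early, so that the large constant $K$ is paid
only once in every $m$ scales. With $K'=2K/(1-\lambda)$, we have for
$\ell\ge m$
\[
x_\ell\le y_{\ell-m}\le\lambda^{-m}2^{\ell(\beta(p)+\epsilon)}T^{-1/p}
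+K'\max_{j\le\ell-m}x_j ,
\]
because $\gamma-1+1/p=\beta(p)$. For $\ell<m$ we have
$x_\ell\le y_0\le2^mT^{-1/p}$. Choose $m\ge1$ with $K'2^{-m\epsilon}\le1/2$.
Then \eqref{eq:goal} follows by induction on $\ell$, with
$C_0=\max(2^m,2\lambda^{-m})$.
\end{proof}

\begin{cor}\label{cor:block}
For $\epsilon>0$, $0<v\le T$ and non-negative $h\in L^p(\T)$,
\[
\Bigl\|\sup_tW_TZ(v,T)(\phi_v\otimes h)\Bigr\|_p
\le C(T/v)^{\beta_++\epsilon}\|h\|_p .
\]
\end{cor}

\begin{proof}
We have $\phi_v\le C\sum_{i\in\Z}e^{-|i|}S_{iv}a_v$. Apply
Proposition~\ref{prop:block} to $F=h^T$ and use \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:norm}]
The corollary with $v=u_0$ gives
$\|\mathcal G_Tf\|_p\le CT^{\beta(p)+\epsilon}\|f\|_p$ for $f\ge0$. Sum over the
powers of two $T\le C\log X$ and apply Lemma~\ref{lem:transfer}.
\end{proof}

For Theorem~\ref{thm:max} we must control all $T$ at once.

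\begin{prop}\label{prop:Lp}
Let $p_0\le p\le2$ and $\epsilon>0$. Then
$\|\mathcal E_sf\|_p\le C2^{\epsilon s}\|f\|_p$.
\end{prop}

\begin{proof}
By sublinearity we may assume $f\ge0$. Let $0<\eta<1$ and $\theta=1+\eta$, let
$d_u$ be as in Lemma~\ref{lem:log}(3), and put
\[
\Delta(u,T)=\sup_tW_TZ(u,T)(\phi_u\otimes d_u).
\]
Let $0<v\le T$. We have $|b_v|\le f_v+d_v$, and by Lemma~\ref{lem:dickman},
\[
|\psi_v|\le C\phi_v,\qquad
\phi_v\le C\sum_{i\in\Z}e^{-|i|/2}S_{iv/2}\zeta_v^\theta .
\]
Hence
\begin{equation}\label{eq:abs}
\sup_t|W_TZ(v,T)(\psi_v\otimes b_v)|
\le C\sup_tW_TZ(v,T)(\zeta_v^\theta\otimes f_v)+C\Delta(v,T).
\end{equation}

To bound the first term on the right, apply \eqref{eq:duhamel} with
$k_u=(u/v)^{2\eta}\zeta_u^\theta$. This family satisfies
$\dot k_u=(S_u-I)k_u+\eta(S_u+I)k_u$. The bracket in \eqref{eq:duhamel} is
therefore at most
\[
(S_u+I)k_u\otimes(|b_u|-\eta f_u)\le C(T/v)^{2\eta}\,\phi_u\otimes d_u .
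\]
Also $k_T\le C(T/v)^{2\eta}/T$. By positivity,
\[
\sup_tW_TZ(v,T)(\zeta_v^\theta\otimes f_v)
\le C(T/v)^{2\eta}\Bigl(\mathcal Lf+\int_v^T\Delta(u,T)\frac{du}u\Bigr).
\]
Insert this in \eqref{eq:abs} and integrate over $v\in[2^{-s-1}T,2^{-s}T]$. We
obtain
\[
\mathcal E_sf\le C2^{2\eta s}
\Bigl(\mathcal Lf+\sup_T\int_{2^{-s-1}T}^T\Delta(u,T)\frac{du}u\Bigr).
\]

Since $\beta_+=0$, Corollary~\ref{cor:block} gives
$\|\Delta(u,T)\|_p\le C2^{\eta s}\|d_u\|_p$ in this range of $u$. Almost every
$u$ lies in at most $s+1$ of the ranges. By H\"older's inequality and
Lemma~\ref{lem:log}(3), the $p$th power of the $L^p$ norm of the last supremum
is at most
\[
C(s+1)^{p-1}2^{\eta sp}\sum_T\int_{2^{-s-1}T}^T\|d_u\|_p^p\frac{du}u
\le C(s+1)^p2^{\eta sp}\|f\|_p^p .
\]
With Lemma~\ref{lem:log}(1), this gives
$\|\mathcal E_sf\|_p\le C(s+1)2^{3\eta s}\|f\|_p$. Take $\eta<\epsilon/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}: sufficiency]
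Let $p_0<p\le2$. Interpolate between Proposition~\ref{prop:L2} and
Proposition~\ref{prop:Lp} at the exponent $p_0$, with $\epsilon$ small in terms
of $p$. This gives $\|\mathcal E_sf\|_p\le C2^{-cs}\|f\|_p$. By
\eqref{eq:split} and Lemmas \ref{lem:transfer} and~\ref{lem:log}(1), $A^*$ is
bounded on $L^p$. For $p>2$, interpolate with the trivial bound on $L^\infty$.
\end{proof}

\section{Divergence Below the Critical Exponent}\label{sect:lower}

We now construct functions for which the estimate \eqref{eq:gamma} is
asymptotically sharp at every prime. We use the following standard consequence
of Wirsing's theorem \cite[Theorem 1.1]{IK}. If $\gamma>0$, and positive numbers
$\gamma_q$ satisfy $\gamma_q=\gamma+O(1/q)$, then for some $c_0>0$,
\begin{equation}\label{eq:wirsing}
\sum_{\substack{n\le y\\ n\text{ squarefree}}}\frac1n\prod_{q\mid n}\gamma_q
\sim c_0(\log y)^\gamma\qquad(y\to\infty).
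\end{equation}

\begin{prop}\label{prop:lower}
For $1<p\le2$ and all large $X$,
\[
\|A_X^*\|_{L^p\to L^p}^p\ge c\sum_{T}T^{p\beta(p)},
\]
where $T$ runs over the powers of $4$ in $[4,\log X]$.
\end{prop}

\begin{proof}
Let $Q$ be the product of the primes $q\le X$, and let
$k_q(x)\in\{0,\ldots,q-1\}$ be the residue of $\lfloor Qx\rfloor$ modulo $q$.
The $k_q$ are independent and uniformly distributed. Adding $1/q$ to $x$ adds a
unit to $k_q$ modulo $q$ and fixes the other residues. So on functions of these
residues, $R_q$ averages over $k_q$.

Put $\sigma_q=\lceil q/p'\rceil/q\in(0,1)$. Let $\xi_q=0$ if $k_q<\sigma_qq$,
and $\xi_q=1$ otherwise. Define
\[
Y=\sum_{q\le X}\xi_q\log q,\qquad
\omega=\prod_{q\le X}\Bigl(\frac{1-\sigma_q}{\sigma_q}\Bigr)^{(1-2\xi_q)/p},
\qquad g_j=\omega\,\mathbf 1_{\{j\le Y<j+1\}}\quad(j\in\Z).
\]
Under Lebesgue measure, $\xi_q=0$ with probability $\sigma_q$. The measure
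$\omega^p\,dx$ is a probability measure under which the $\xi_q$ are independent
and $\xi_q=1$ with probability $\sigma_q$. In particular
$\sum_j\|g_j\|_p^p=1$, so
\begin{equation}\label{eq:normlower}
\|A_X^*\|_{L^p\to L^p}^p\ge\int\sum_j(A_X^*g_j)^p .
\end{equation}

Changing one $\xi_q$ from $1$ to $0$ lowers $Y$ by $\log q$ and multiplies
$\omega$ by $((1-\sigma_q)/\sigma_q)^{2/p}$. For squarefree $n\le X$ put
\[
h(n,x)=\prod_{q\mid n}\xi_q(x)\,\sigma_q
\Bigl(\frac{1-\sigma_q}{\sigma_q}\Bigr)^{2/p},
\]
and put $h(n,x)=0$ for all other $n$. In the average defining $R_ng_j(x)$, keep
only the points at which $\xi_q=0$ for every $q\mid n$. This gives
\[
R_ng_j(x)\ge\omega(x)h(n,x)\qquad\text{if }e^{Y(x)-j-1}<n\le e^{Y(x)-j}.
\]
Call this range of $n$ the $j$th window at $x$. Taking
$N=\min(X,e^{Y(x)-j})$, we find that
\[
A_X^*g_j(x)\ge\frac{\omega(x)}e\sum_{n\text{ in the $j$th window}}\frac{h(n,x)}n .
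\]

For each $T$ in the statement, the range $T/2<\log n\le T$ meets at most $T$
windows, and no window meets two of these ranges. By H\"older's inequality,
\[
\sum_j(A_X^*g_j(x))^p\ge e^{-p}\omega(x)^p\sum_TT^{1-p}
\Bigl(\sum_{T/2<\log n\le T}\frac{h(n,x)}n\Bigr)^p .
\]
We integrate and apply Jensen's inequality for the measure $\omega^p\,dx$. For
squarefree $n\le X$, the mean of $h(n,\cdot)$ under this measure is
$\prod_{q\mid n}\gamma_q$, where
\[
\gamma_q=\sigma_q^{2/p'}(1-\sigma_q)^{2/p}=\gamma(p)+O(1/q).
\]
By \eqref{eq:wirsing}, the inner sum has mean at least $cT^{\gamma(p)}$. Since
$1-p+p\gamma(p)=p\beta(p)$, the proposition follows from
\eqref{eq:normlower}.
\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{thm:max} and \ref{thm:norm}]
The term with the largest $T$ in Proposition~\ref{prop:lower} gives the lower
bound in Theorem~\ref{thm:norm}. At $p=p_0$ every term equals $1$, so
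\[
\|A_X^*\|_{L^{p_0}\to L^{p_0}}\ge c(\log\log X)^{1/p_0}.
\]
Thus $A^*$ is unbounded on $L^{p_0}$. By interpolation with $L^\infty$, it is
unbounded on $L^p$ for every $1\le p\le p_0$.
\end{proof}

\section{Questions and Remarks}

\begin{rem}
The upper bounds use only that the $R_n$ are commuting conditional expectations
with $R_{mn}=R_mR_n$ for coprime $m$ and $n$. In Lemma~\ref{lem:smooth}, the
joint eigenspaces of the finitely many $R_q$ involved can replace the
characters. So the same maximal inequalities hold for every
probability-preserving action of $\mathbb Q/\Z$, with $R_n$ the average over
the subgroup of order $n$.
\end{rem}

\begin{quest}
Does $A_Nf$ converge almost everywhere for every $f\in L^{p_0}$?
\end{quest}

This is the only exponent left undecided by Theorems \ref{big:conv}
and~\ref{big:rate}. The question is equivalent to a weak type $(p_0,p_0)$
inequality for $A^*$; we have shown that the strong type inequality fails.

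\begin{quest}
For $1<p<p_0$, does the upper bound in Theorem~\ref{thm:norm} hold with
$\epsilon=0$?
\end{quest}

\begin{quest}
Let $f\in L^1$. Is it true that, for almost every $x$, $R_nf(x)\to\int f$ along
a set of $n$ of natural density one?
\end{quest}

Theorem~\ref{big:rate} does not exclude this, since the averages can be large
on account of a sparse set of $n$.

\end{document}
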